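# Gaussian complex zeroes at vanishing intensity: hidden determinants and multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** Up to trivial changes, the Peres–Virág series is the only Gaussian analytic function with determinantal zeroes. We show that the zeroes of the holomorphic log-correlated field on the disc are nevertheless a mixture of determinantal processes. Their tail σ-field is generated by the Wick square of the boundary values. Given the Wick square, they form the determinantal process of an explicit Bergman-type space, and the number of zeroes in a large disc is asymptotically normal. We also show that, as the intensity tends to zero, the zeroes of the hyperbolic Gaussian analytic function converge to Gaussian multiplicative chaos, and we settle a conjecture of Buckley and Nishry on this limit.

## 1. Introduction

### 1.1. Statement of results

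Let $\{\zeta_m\}$ be independent standard complex Gaussians. On the unit disc $\mathbb D$ consider the Gaussian analytic functions (GAFs)
$$f_0(z)=\sum_{m\ge1}\frac{\zeta_m}{\sqrt m}z^m,\qquad f_L(z)=\sum_{m\ge0}\sqrt{\frac{\Gamma(L+m)}{\Gamma(L)\,m!}}\,\zeta_mz^m\quad(L>0).$$
Write $n_L(r)$ for the number of zeroes of $f_L$ in $D_r=\{|z|<r\}$, and $\hat n_L(r)$ for this number normalised to have mean $0$ and variance $1$. Put $\ell(z)=\log\frac1{1-|z|^2}$. Buckley and Nishry [BN] proved that, as $r\to1$,
$$\mathbb E[n_0(r)]\sim\frac1{2(1-r)\ell(r)},\qquad \operatorname{Var}[n_0(r)]\simeq\frac1{(1-r)^2\ell(r)^4},\tag{1}$$
and that $\hat n_0(r)$ converges to a multiple of the Gumbel variable $X_0=\sum_{m\ge1}(|\zeta_m|^2-1)/m$. Our main result describes the law of the whole zero set.

Let $f(z)=f_0(z)/z=\sum_{m\ge0}c_mz^m$, and let $Z$ be its zero set. The *tail σ-field* of $Z$ is
$$\mathcal T=\bigcap_{r<1}\mathcal F_r,\qquad \mathcal F_r=\sigma(Z\setminus D_r).$$
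All σ-fields are completed. Write $S_Nf=\sum_{m<N}c_mz^m$, and let $P$ denote the Poisson integral from the unit circle $\mathbb T$. The limit
$$U(z)=\lim_{N\to\infty}\Big(P\big[|S_Nf|^2\big](z)-\log N\Big)\tag{2}$$
exists almost surely (Lemma 4). Up to Euler's constant $\gamma_e$, it is the harmonic extension of the Wick square $:\!|f_0|^2\!:$ on $\mathbb T$. In particular $U(0)=X_0+\gamma_e$.

Let $dA$ be planar Lebesgue measure divided by $\pi$, and put $d\nu=e^{-U}dA$. Let $M_p(r,\psi)$ be the $L^p$ mean of $\psi$ on the circle $|z|=r$. Define $\mathcal B_U$ to be the closure in $L^2(\nu)$ of
$$\mathcal B_U^0=\Big\{\psi\in L^2(\nu):\ \psi\text{ is holomorphic in }\mathbb D,\ \ M_4(r,\psi)=o\big(\sqrt{\ell(r)}\big)\text{ as }r\to1\Big\}.$$

**Theorem 1.**

(i) *The tail σ-field of $Z$ is $\mathcal T=\sigma(U)$.*

(ii) *Conditionally on $U$, the set $Z$ is the determinantal process given by the orthogonal projection of $L^2(\nu)$ onto $\mathcal B_U$.*

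(iii) *The kernel of this projection is*
$$\mathcal K(z,w)=\frac{\mathbb E\big[f(z)\overline{f(w)}\mid U\big]}{1-z\bar w}.$$

*Remarks.*

1. Part (ii) says that the conditional correlation functions with respect to $\nu$ are $\det[\mathcal K(z_i,z_j)]$.
2. The growth condition is essential. Since $U$ is harmonic, the space of *all* holomorphic functions in $L^2(\nu)$ gives the zeroes of $f_1$, whatever $U$ may be.
3. We do not determine the tail σ-field for $L>0$. It is natural to ask whether (i) extends to $0<L<\frac12$.

It follows that the non-normality found in [BN] is due entirely to the boundary variable $U$.

**Corollary 2.**

(i) *Almost surely, as $r\to1$,*
$$\frac1{(1-r)\ell(r)^2}\lesssim\operatorname{Var}[n_0(r)\mid U]\lesssim\frac1{(1-r)\ell(r)},$$
*and, conditionally on $U$,*
$$\frac{n_0(r)-\mathbb E[n_0(r)\mid U]}{\sqrt{\operatorname{Var}[n_0(r)\mid U]}}\to\mathcal N_{\mathbb R}(0,1)\quad\text{in law}.$$

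(ii) *There is a coupling in which $Z$ is contained in the zero set of $f_1$.*

We next let $L\to0$. For complex $\gamma$ with $|\gamma|<1$, the Gaussian multiplicative chaos $\mathrm{GMC}^\gamma$ is the almost sure weak limit, as $N\to\infty$, of the measures
$$\exp\bigg(\sum_{m=1}^N\Big(\frac{2\operatorname{Re}(\bar\gamma\zeta_me^{im\theta})}{\sqrt m}-\frac{|\gamma|^2}m\Big)\bigg)\frac{d\theta}{2\pi}.$$
As in [BN], for $0<q<1$ put
$$\Phi_q(x)=\frac{\sqrt{1-q^2}}q\bigg(\frac{e^{-qx^2/(1-q)}}{1-q}-1\bigg),$$
and let $\Phi_0(x)=1-x^2$ and $\Phi_1=0$.

**Theorem 3.** *Let $L\to0$ and $r\to1$ simultaneously.*

(i) *With $q=(1-r^2)^L$, we have $\hat n_L(r)-\Phi_q(|\zeta_0|)\to0$ in $L^2$.*

(ii) *Suppose that $\sqrt L\,\ell(r)\to\sigma\in(0,\infty)$. Condition on $\zeta_0$ and put $\gamma=-\zeta_0/\sigma$. If $|\gamma|>1$, then $n_L(r)=0$ with probability tending to one. If $|\gamma|<1$, then*
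$$\frac1{\mathbb E[n_L(r)\mid\zeta_0]}\sum_{a\in D_r:\,f_L(a)=0}\delta_{\arg a}\longrightarrow\mathrm{GMC}^\gamma\quad\text{weakly, in probability.}$$

*Remarks.*

1. It is conjectured in [BN, Section 5.4] that $\hat n_L(r)\to\Phi_\eta(|\zeta_0|)$ in $L^2$ when $q\to\eta$ and $L/(1-r)\to\infty$. Part (i) proves this for $\eta<1$. For $\eta=1$ it gives convergence in probability. Convergence in $L^2$ is then impossible, because the variance is $1$.
2. By the Fyodorov–Bouchaud formula [R, CN], the limit of $n_L(r)/\mathbb E[n_L(r)\mid\zeta_0]$ in (ii) has the law of $\mathbf e^{-|\gamma|^2}/\Gamma(1-|\gamma|^2)$, where $\mathbf e$ is a standard exponential variable.

### 1.2. Background and motivation

For $L>0$ the zeroes of $f_L$ are invariant under the automorphisms of the disc. The function $f_0$ is the limit of $(f_L-\zeta_0)/\sqrt L$. It is the GAF of the Dirichlet space (see [HS]), and its boundary values form the log-correlated field on the circle.

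Peres and Virág [PV] showed that the zeroes of $f_1$ are determinantal, with the Bergman kernel. Other determinantal processes are zero sets of non-Gaussian functions [K, FGHZ]. Among non-degenerate GAFs, however, Abreu [A] has shown that $f_1$ is the only example with a Hermitian kernel, up to a change of variable and a zero-free factor.

Determinantal processes with Hermitian kernels have trivial tails (see [BQS]), and their counting statistics satisfy a central limit theorem whenever the variance diverges. The results of [BN] therefore suggest that $Z$ is very far from determinantal. Theorem 1 shows that the tail is the only obstruction.

In [BN] the link with multiplicative chaos is a heuristic derivation of the Gumbel law. Theorem 3 obtains the chaos itself from the zeroes, throughout the subcritical phase.

### 1.3. Related work

The closest precedent for Sections 3 and 4 is the work of Bufetov and Qiu [BQ] and Bufetov [Bu] on $f_1$. Starting from the determinantal property, they express Palm measures through Blaschke products. Cauchy's determinant then gives the conditional law in a compact set. We argue in the opposite direction, starting from the Gaussian density.

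Martingales of conditional kernels appear in [BQS]. Lemma 6 is a variant of the reconstruction theorem in [PV]. Conditioning on the zeroes outside a disc was studied in the plane by Ghosh and Peres [GP].

For Theorem 3(ii) we borrow Berestycki's truncation [Be], and the description of chaos by Cameron–Martin shifts emphasised by Shamov [S]. A related limit theorem, for level sets of the discrete free field, is due to Biskup and Louidor [BL].

Section 2 sketches the argument. Sections 3–5 prove Theorem 1 and Corollary 2. Section 6, which is independent of them, proves Theorem 3.

*Notation.* The symbols $\lesssim$ and $\simeq$ denote one-sided and two-sided bounds up to constants. We use the Kac–Rice formula for a GAF $F$, centred or not:
$$\mathbb E\sum_{\substack{a_1,\dots,a_n\\ \text{distinct zeroes}}}\Psi(\mathbf a,F)=\int p_{\mathbf a}(0)\,\mathbb E\Big[\Psi(\mathbf a,F)\prod_i|F'(a_i)|^2\,\Big|\,F(a_i)=0\ \forall i\Big]\,dA^{\otimes n}.$$
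Here $p_{\mathbf a}$ is the density of $(F(a_i))_i$ with respect to $dA^{\otimes n}$. For $\Psi=1$ the integrand is the correlation function $\rho_n(\mathbf a)$. The conditional law weighted by $\prod|F'(a_i)|^2$ is the *Palm measure* at $\mathbf a$.

## 2. Outline of the method

Formally, $f$ has density $e^{-\|h\|^2}$, where $\|h\|^2=\sum(m+1)|h_m|^2$. Let
$$b_a(z)=\frac{|a|}a\,\frac{a-z}{1-\bar az}.$$
Carleson's formula [C] gives $\|b_ah\|^2=\|h\|^2+P[|h|^2](a)$. Multiplication by $b_a$ does not change $|h|$ on $\mathbb T$. Once the boundary modulus is fixed, the Gaussian density therefore acts on the zeroes as an external potential, and after renormalisation this potential is $U$. The only interaction comes from a Jacobian, which is a Cauchy determinant. This makes $Z$ determinantal given $\mathcal T$.

The main difficulty is to show that the resulting kernel depends only on $U$. Cauchy's formula for $\psi/f$ shows that the kernel reproduces every $\psi\in\mathcal B_U^0$. We must then show that it belongs to $\mathcal B_U^0$ itself, whereas the obvious bound on its growth is only $O(\sqrt\ell)$.

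The gain comes from a loss of phase. The expected number of zeroes near a fixed radius diverges, though only like $\log\ell$. Each such zero changes the argument of $f$ at the end of the radius by a definite amount. We show that, as a result, the tail retains no information on this argument.

## 3. Adding a zero

Let $\Omega$ be the set of functions $h=\sum h_mz^m$ with $h_m=O(m^{-1/3})$ for which the limit (2), with $h$ in place of $f$, exists locally uniformly. Denote this limit by $U_h$.

**Lemma 4.** *Almost surely $f\in\Omega$. Moreover, $h\in\Omega$ if and only if $b_ah\in\Omega$, and in that case $U_{b_ah}=U_h$.*

*Proof.* The bound on $c_m$ follows from the Borel–Cantelli lemma. The harmonic functions
$$P[|S_Nf|^2](z)-\sum_{m=1}^N\frac1m=\sum_{m<N}\big(|c_m|^2-\mathbb E|c_m|^2\big)+2\operatorname{Re}\sum_{k\ge1}z^k\sum_{m<N-k}c_{m+k}\bar c_m$$
form a martingale in $N$. Each of their coefficients has second moment at most $\pi^2/6$. They therefore converge almost surely in $L^2(\partial D_r)$ for each $r<1$, and hence locally uniformly.

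For the second claim we may replace $b_a$ by $\beta_a=(z-a)/(1-\bar az)$. Write $h=(1-\bar az)p$ and $H=\beta_ah=(z-a)p$. With $p_{-1}=0$ we have
$$h_m=p_m-\bar ap_{m-1},\qquad H_m=p_{m-1}-ap_m,\qquad p_m=\sum_{j\le m}\bar a^{m-j}h_j=\sum_{j>m}a^{j-m-1}H_j.\tag{3}$$
If one of the three sequences is $O(m^{-1/3})$, then so are the others. Further,
$$\beta_aS_Nh-S_NH=\frac{(1-|a|^2)\,p_{N-1}z^N}{1-\bar az},$$
and this has norm $O(N^{-1/3})$ in $L^2(\mathbb T)$. If $h$ or $H$ lies in $\Omega$, then its partial sums have norm $O(\sqrt{\log N})$. Hence $|S_Nh|^2-|S_NH|^2\to0$ in $L^1(\mathbb T)$. ∎

For $h\in\Omega$ put
$$\lambda(a,h)=\frac{|h(a)|^2e^{-U_h(a)}}{1-|a|^2}.$$

**Proposition 5.** *For every measurable $\Psi\ge0$,*
$$\mathbb E\sum_{a\in Z}\Psi(a,f)=\mathbb E\int_{\mathbb D}\Psi(a,b_af)\,\lambda(a,f)\,dA(a).\tag{4}$$

*Proof.* The law of $f$ is invariant under multiplication by unimodular constants, so we may again use $\beta_a$. Write $\tilde f=f-c_0$. We integrate over $c_0$ and apply the area formula to $a\mapsto-\tilde f(a)$. The left-hand side of (4) becomes
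$$\int\mathbb E\Big[\Psi(a,H)\,|H'(a)|^2e^{-|H_0|^2}\Big]dA(a),\qquad H=\tilde f-\tilde f(a).$$
Fix $a$, and let $\mathbb Q$ be the law of $h=H/\beta_a$ under the finite measure $e^{-|H_0|^2}\mathbb P$. Adding a constant preserves $\Omega$, so $\mathbb Q$ is carried by $\Omega$. Since $|H'(a)|=|h(a)|/(1-|a|^2)$, it suffices to show that $\mathbb Q$ has density $(1-|a|^2)e^{-U_h(a)}$ with respect to the law of $f$.

We compare the densities of $(p_0,\dots,p_{N-1})$, in the notation of (3). Under the law of $f$ the density with respect to $dA^{\otimes N}$ is
$$N!\exp\Big(-\sum_{m<N}(m+1)|h_m|^2\Big).$$
To compute it under $\mathbb Q$, note that $p_{N-1}=\sum_{j\ge N}a^{j-N}c_j$ is $\mathbb P$-independent of $c_1,\dots,c_{N-1}$. Its variance $t_N$ satisfies $1/t_N=(1-|a|^2)(N+1)+O(1)$. The change of variables from $(c_1,\dots,c_{N-1},p_{N-1})$ to $(p_0,\dots,p_{N-1})$ has determinant one. The density under $\mathbb Q$ is therefore
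$$\frac{N!}{t_N}\exp\Big(-\sum_{m<N}(m+1)|H_m|^2-\frac{|p_{N-1}|^2}{t_N}\Big).$$

By (3), $|h_m|^2-|H_m|^2=(1-|a|^2)(|p_m|^2-|p_{m-1}|^2)$. Summing by parts, the ratio of the second density to the first is
$$(1-|a|^2)\exp\Big(\log N-(1-|a|^2)\sum_{m<N}|p_m|^2+O\big(|p_{N-1}|^2+N^{-1}\big)\Big).$$
On the other hand,
$$P[|S_Nh|^2](a)=(1-|a|^2)\Big\|\frac{S_Nh}{1-\bar az}\Big\|_{L^2(\mathbb T)}^2=(1-|a|^2)\sum_{m<N}|p_m|^2+|ap_{N-1}|^2.$$
So the ratio tends to $(1-|a|^2)e^{-U_h(a)}$ at every $h\in\Omega$. This limit is finite almost everywhere for both measures. By the martingale form of the Lebesgue decomposition, it is the required density. ∎

We iterate (4), using Lemma 4 and Cauchy's identity
$$\det\Big[\frac1{1-a_i\bar a_j}\Big]=\frac{\prod_{i<j}|b_{a_i}(a_j)|^2}{\prod_i(1-|a_i|^2)}.$$
The result is
$$\mathbb E\sum_{\substack{a_1,\dots,a_n\in Z\\\text{distinct}}}\Psi(\mathbf a,f)=\mathbb E\int_{\mathbb D^n}\Psi(\mathbf a,b_{a_1}\cdots b_{a_n}f)\det\Big[\frac{f(a_i)\overline{f(a_j)}}{1-a_i\bar a_j}\Big]d\nu^{\otimes n}.\tag{5}$$

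## 4. Conditioning on the tail

Put
$$B_r=\prod_{a\in Z\cap D_r}b_a,\qquad g_r=f/B_r,\qquad\mathcal G_r=\sigma(g_r).$$
Replacing $f$ by $b_af$, with $a\in D_r$, does not change $g_r$.

**Lemma 6.** *We have $\mathcal F_r=\sigma(|g_r|)$. Consequently $U$ is $\mathcal T$-measurable.*

*Proof.* The zero set of $g_r$ is $Z\setminus D_r$, which gives one inclusion. For the other, let $P_s$ be the Poisson integral in $D_s$, where $s>\max(r,|z|)$. The Poisson–Jensen formula reads
$$\log|g_r(z)|^2=P_s\big[\log|f|^2\big](z)-P_s\big[\log|B_r|^2\big](z)+\sum_{a\in Z,\ r\le|a|<s}\log\Big|\frac{s(z-a)}{s^2-\bar az}\Big|^2.$$
The last term is $\mathcal F_r$-measurable, and the second tends to $0$ as $s\to1$.

The covariance of $\log|f|^2$ at $se^{i\theta}$ and $se^{i\theta'}$ is $\sum_{k\ge1}k^{-2}|\varrho|^{2k}$, where $\varrho$ is the correlation of the two values of $f$ (see [BN, Section 2]). For $\theta\ne\theta'$ we have $\varrho\to0$. So the variance of the first term tends to $0$. Thus $\log|g_r(z)|$ is a limit in probability of $\mathcal F_r$-measurable variables.

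Finally, $|g_r|$ determines $g_r$ up to a unimodular constant. It therefore determines $U_{g_r}=U$. ∎

Until the proof of Theorem 1 is complete, we *define*
$$\mathcal K(z,w)=\frac{\mathbb E[f(z)\overline{f(w)}\mid\mathcal T]}{1-z\bar w}.$$

**Proposition 7.** *Given $\mathcal T$, the process $Z$ is determinantal with kernel $\mathcal K$ with respect to $\nu$. Almost surely, $\mathcal K(\cdot,w)\in L^2(\nu)$ for all $w\in\mathbb D$.*

*Proof.* Apply (5) to the tuples that exhaust $Z\cap D_r$. For measurable $F,G\ge0$ this gives
$$\mathbb E[G(g_r)F(Z\cap D_r)]=\mathbb E\bigg[G(f)\mathbf 1_{\{Z\cap D_r=\emptyset\}}\sum_{n\ge0}\frac1{n!}\int_{D_r^n}F(\mathbf a)\det\Big[\frac{f(a_i)\overline{f(a_j)}}{1-a_i\bar a_j}\Big]d\nu^{\otimes n}\bigg].$$
Hence, given $g_r$, the configuration $Z\cap D_r$ has density proportional to $\det[\mathcal L(a_i,a_j)]$, where
$$\mathcal L(z,w)=\frac{g_r(z)\overline{g_r(w)}}{1-z\bar w}.$$
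This law depends only on $|g_r|$, so it is also the law given $\mathcal F_r$.

The operator $\mathcal L$ is positive and of trace class on $L^2(D_r,\nu)$. By Macchi's theorem [M], a process with such a density is determinantal with kernel $\mathcal K_r=\mathcal L(1+\mathcal L)^{-1}$. This kernel is holomorphic in $z$ and $\bar w$. Since $\mathcal K_r^2\le\mathcal K_r$, it satisfies
$$\int_{D_r}|\mathcal K_r(z,w)|^2\,d\nu(z)\le\mathcal K_r(w,w).\tag{6}$$

By (4), the conditional intensity with respect to $dA$ at $a\in D_r$ is $\mathbb E[\lambda(a,f)\mid\mathcal F_r]$. Therefore
$$\mathcal K_r(z,w)=\frac{\mathbb E[f(z)\overline{f(w)}\mid\mathcal F_r]}{1-z\bar w}$$
on the diagonal, and by analyticity on all of $D_r\times D_r$.

The reverse martingale theorem now shows that $\mathcal K_r\to\mathcal K$ locally uniformly, almost surely. For continuous, compactly supported $\chi:\mathbb D\to[0,1]$ and $r$ close to $1$,
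$$\mathbb E\Big[\prod_{a\in Z}(1-\chi(a))\,\Big|\,\mathcal F_r\Big]=\sum_{n\ge0}\frac{(-1)^n}{n!}\int\det[\mathcal K_r(a_i,a_j)]\prod_i\chi(a_i)\,d\nu^{\otimes n}.$$
Hadamard's inequality allows us to let $r\to1$, which proves the first claim. The second follows from (6) and Fatou's lemma. ∎

## 5. Identifying the kernel

### 5.1. Loss of phase

Fix $\xi\in\mathbb T$. The closed subspaces $V_r=\overline{B_r(\xi)}\,L^2(\mathcal G_r)$ of $L^2(\mathbb P)$ decrease with $r$, because $g_s$ and $B_s/B_r$ are functions of $g_r$ when $s>r$.

**Proposition 8.** $\bigcap_{r<1}V_r=\{0\}$.

The proof uses the zeroes in the region
$$R_T=\{s\xi e^{i\theta}:\ |\theta|\le(1-s)/2,\ \ T\le\ell(s)\le T^2\}.$$
For $a=s\xi e^{i\theta}\in R_T$ we have
$$|1-b_a(\xi)|=\frac{(1-s)|1+e^{-i\theta}|}{|1-se^{-i\theta}|}\ge1.\tag{7}$$
Near $\mathbb T$ the intensity of $Z$ satisfies $\rho_1(a)\simeq(1-|a|^2)^{-2}\ell(a)^{-1}$. Under the map $\ell$, the measure $(1-|a|^2)^{-2}dA$ on $R_T$ becomes comparable to Lebesgue measure on $[T,T^2]$. Hence $e_T=\mathbb E[\#(Z\cap R_T)]\simeq\log T$. Put
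$$\Sigma_T=\frac{\#(Z\cap R_T)}{e_T},\qquad\Sigma_T'=\frac1{e_T}\int_{R_T}\lambda(a,f)\,dA(a).$$
By (4), both have mean $1$.

**Lemma 9.** *As $T\to\infty$, the variables $\Sigma_T$ and $\Sigma_T'$ are bounded in $L^2$, and $\Sigma_T\to1$ weakly in $L^2$.*

*Proof.* Write $\Lambda(a)=(1-|a|^2)^2\lambda(a,f)$. We claim that
$$\mathbb E[\Lambda(a)\Lambda(a')]\lesssim\frac1{\ell(a)\,(1+|\ell(a')-\ell(a)|)}\tag{8}$$
for almost all pairs with $a\in R_T$ and $|1-a'\bar a|\lesssim1-|a|$. This includes the pairs in $R_T$ with $|a|\le|a'|$.

Suppose first that $|b_a(a')|\ge\frac12$. By (5),
$$\rho_2(a,a')=|b_a(a')|^2\,\mathbb E[\lambda(a,f)\lambda(a',f)].\tag{9}$$
We bound $\rho_2$ by the Kac–Rice formula for $f_0$. We have $\operatorname{Var}f_0'(a)=(1-|a|^2)^{-2}$, and Gaussian conditioning reduces variances. So the left-hand side of (8) is at most $8/(\ell(a)v)$, where $v=\operatorname{Var}[f_0(a')\mid f_0(a)]$.

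The increment $f_0(a')-f_0(a)$ has variance
$$d=-\log(1-|b_a(a')|^2)=\ell(a')-\ell(a)+O(1),\qquad d\ge\log\tfrac43.$$
Its covariance with $f_0(a)$ is $\log\frac{1-|a|^2}{1-a'\bar a}=O(1)$. Thus $v=d-O(1/T)$, and (8) follows.

Now suppose that $|b_a(a')|<\frac12$. The function $|f|^2e^{-U}$ is subharmonic. So $\Lambda(a')$ is at most a constant times the average of $\Lambda$ over $\{\frac58\le|b_a|\le\frac34\}$, and (8) follows from the first case.

Integrating (8) gives
$$\mathbb E[(\Sigma_T')^2]\lesssim\frac1{\log^2T}\int_T^{T^2}\!\int_x^{T^2}\frac{dy\,dx}{x(1+y-x)}\lesssim1.$$
By (9), $\mathbb E[\Sigma_T^2]\le e_T^{-1}+\mathbb E[(\Sigma_T')^2]$.

Finally, let $G$ be a continuous, compactly supported function of finitely many coefficients of $f$. Such functions are dense in $L^2$. As $|a|\to1$, the correlations of $f(a)$ and $f'(a)$ with each other, and with each $c_m$, tend to $0$. The Palm expectation of $G$ at $a$ therefore tends to $\mathbb E[G]$. Since $\mathbb E[G\Sigma_T]$ is an average of these Palm expectations, it also tends to $\mathbb E[G]$. ∎

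*Proof of Proposition 8.* Let $W\in\bigcap V_r$. Dividing by $|W|$ where $W\neq0$, we may assume that $|W|\le1$.

Since $\lambda>0$ almost everywhere, (4) shows that $b_af$ avoids any given null set for almost every pair $(a,f)$. The definition of $V_r$ therefore gives
$$W(b_af)=\overline{b_a(\xi)}\,W(f)\quad\text{for almost every }(a,f).$$

Choose $G$ as in the last proof, with $\|W-G\|_2\le\varepsilon$. As $|a|\to1$ we have $b_a\to1$ locally uniformly. Hence $|G(b_ah)-G(h)|\le\omega_T$ for all $h$ and all $a\in R_T$, where $\omega_T\to0$. By (7), for $a\in R_T$,
$$|W(b_af)|\le|W(b_af)-W(f)|\le|W-G|(b_af)+|W-G|(f)+\omega_T.$$
Multiply by $\lambda(a,f)/e_T$, integrate over $R_T$, take expectations and apply (4). By Lemma 9 this gives
$$\mathbb E\big[|W|\Sigma_T\big]\le\mathbb E\big[|W-G|(\Sigma_T+\Sigma_T')\big]+\omega_T\le C\varepsilon+\omega_T.$$
Letting $T\to\infty$ we get $\mathbb E|W|\le C\varepsilon$. Hence $W=0$. ∎

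### 5.2. Growth of the kernel

Define radii $r_j$ by $\ell(r_j)=2^j$, for $j\ge0$.

**Lemma 10.** *For each $w\in\mathbb D$, almost surely $\mathcal K(\cdot,w)\in\mathcal B_U^0$.*

*Proof.* We first show that $M^*=\sup_j2^{-j/2}M_8(r_j,f)$ is in $L^2$. By the Hausdorff–Young and Hölder inequalities,
$$\Big\|\sum_m\frac{x_mz^m}{\sqrt{m+1}}\Big\|_{L^8(\mathbb T)}\le\Big\|\Big(\frac{x_m}{\sqrt{m+1}}\Big)\Big\|_{\ell^{8/7}}\lesssim\|x\|_{\ell^2}.$$
The Gaussian Poincaré inequality then gives $\operatorname{Var}M_8(r_j,f)\lesssim1$. Also $\mathbb E[M_8(r_j,f)]\lesssim2^{j/2}$. Hence $\mathbb E[(M^*)^2]\lesssim1+\sum_j2^{-j}<\infty$.

Next write
$$F_r(z)=\mathbb E[f(z)\overline{f(w)}\mid\mathcal G_r]=g_r(z)h_r(z),\qquad h_r(z)=\mathbb E[B_r(z)\overline{f(w)}\mid\mathcal G_r].$$
The function $h_r$ is holomorphic in $\mathbb D$ and continuous on $\overline{\mathbb D}$. For $\xi\in\mathbb T$, the variable $\overline{B_r(\xi)}h_r(\xi)$ is the orthogonal projection of $\overline{f(w)}$ onto $V_r$. Proposition 8 therefore gives $\mathbb E|h_r(\xi)|^2\to0$. Every moment of $|h_r(\xi)|$ is bounded by the corresponding moment of $|f(w)|$, so
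$$\mathbb E\|h_r\|_{L^8(\mathbb T)}^8\to0\quad\text{as }r\to1.\tag{10}$$

For fixed $r$ we have $|B_r(z)|\to1$ uniformly as $|z|\to1$. By Hölder's inequality,
$$\limsup_j2^{-j/2}M_4(r_j,F_r)\le M^*\|h_r\|_{L^8(\mathbb T)}.$$
The sequence on the left is dominated by the integrable variable $\mathbb E[M^*|f(w)|\mid\mathcal G_r]$. Moreover, $(1-z\bar w)\mathcal K(z,w)=\mathbb E[F_r(z)\mid\mathcal T]$. Minkowski's inequality and the reverse Fatou lemma now give
$$\limsup_j2^{-j/2}M_4(r_j,\mathcal K(\cdot,w))\le\frac{\mathbb E\big[M^*\|h_r\|_{L^8(\mathbb T)}\mid\mathcal T\big]}{1-|w|}.$$
By (10) the right-hand side tends to $0$ in $L^1$ as $r\to1$, so the left-hand side vanishes. Since $M_4$ increases with the radius, this is the required growth condition. Membership of $L^2(\nu)$ is part of Proposition 7. ∎

### 5.3. Completing the proof of Theorem 1

Fix $w\in\mathbb D$, a polynomial $\psi$ and a radius $r=r_j>|w|$. With $z=re^{i\theta}$, the residue theorem gives, almost surely,
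$$\psi(w)=\sum_{a\in Z\cap D_r}\frac{\psi(a)f(w)}{f'(a)(w-a)}+\int_{-\pi}^{\pi}\psi(z)\frac{f(w)}{f(z)}\frac z{z-w}\frac{d\theta}{2\pi}.$$
We take conditional expectations given $\mathcal T$, applying (4) to the sum. The identity we need is
$$\frac{(b_af)(w)}{(b_af)'(a)\,(w-a)}\,\lambda(a,f)=\frac{f(w)\overline{f(a)}}{1-w\bar a}\,e^{-U(a)}.$$
A tail event is determined by $g_r$, so it is unaffected when $f$ is replaced by $b_af$. The integrals converge absolutely on tail events where $\sup_{D_r}|U|$ is bounded. We obtain
$$\psi(w)=\int_{D_r}\mathcal K(w,a)\psi(a)\,d\nu(a)+\int_{-\pi}^{\pi}\psi(z)E_w(z)\frac z{z-w}\frac{d\theta}{2\pi},\tag{11}$$
where $E_w(z)=\mathbb E[f(w)/f(z)\mid\mathcal T]$. Almost surely (11) holds for all such $j$ and all monomials. By uniform approximation on $\overline{D_r}$, it then holds for all holomorphic $\psi$ on $\mathbb D$ at once.

By Hölder's inequality,
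$$\mathbb E\Big|\frac{f(w)}{f(z)}\Big|^{4/3}\le\big(\mathbb E|f(w)|^{12}\big)^{1/9}\big(\mathbb E|f(z)|^{-3/2}\big)^{8/9}\lesssim\ell(z)^{-2/3}.$$
Fatou's lemma shows that $\liminf_j2^{j/2}M_{4/3}(r_j,E_w)<\infty$ almost surely.

If $\psi\in\mathcal B_U^0$, then $M_4(r_j,\psi)=o(2^{j/2})$. The last term of (11) therefore tends to $0$ along a subsequence, and
$$\psi(w)=\langle\psi,\mathcal K(\cdot,w)\rangle_{L^2(\nu)}.$$
Point evaluations are continuous on $\mathcal B_U$, so this extends to all $\psi\in\mathcal B_U$. Together with Lemma 10, it shows that $\mathcal K(\cdot,w)$ is the reproducing kernel of $\mathcal B_U$ at $w$. Almost surely this holds for a countable dense set of $w$, and by continuity for all $w$.

In particular, two copies of $f$ that are conditionally independent given $U$ almost surely have the same kernel $\mathcal K$. Thus $\mathcal K$ is $\sigma(U)$-measurable. By Proposition 7, so is the conditional law of $Z$ given $\mathcal T$. For $E\in\mathcal T$ it follows that $\mathbf 1_E=\mathbb P[E\mid\mathcal T]$ is $\sigma(U)$-measurable.

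With Lemma 6 this proves (i). Parts (ii) and (iii) now follow from Proposition 7. ∎

### 5.4. Proof of Corollary 2

Write $e^{-U}=|\phi|^2$, with $\phi$ holomorphic. Then $\phi\mathcal B_U$ is a closed subspace of the unweighted Bergman space. Given $U$, the process $Z$ is governed by the orthogonal projection $\Pi$ of $L^2(dA)$ onto this subspace.

If two locally trace class positive contractions are ordered, then their determinantal processes are stochastically ordered [G, Ly]. Since $\Pi$ is dominated by the Bergman projection, the Peres–Virág theorem gives (ii).

For (i), let $m(r)$ and $v(r)$ be the conditional mean and variance of $\#(Z\cap D_r)=n_0(r)-1$. By (1),
$$\frac{\operatorname{Var}m(r)}{(\mathbb E\,m(r))^2}\lesssim\ell(r)^{-2}.$$
Apply Chebyshev's inequality and the Borel–Cantelli lemma along $\ell(r)=\delta j$. Then use the monotonicity of $m$ and let $\delta\to0$. This gives $m(r)\sim1/(2(1-r)\ell(r))$ almost surely.

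In the normalised monomial basis of the Bergman space, the compression of $\mathbf 1_{D_r}$ is diagonal, with entries $x_k=r^{2k+2}$. Hence $m(r)=\sum_k\Pi_{kk}x_k$, and
$$m(r)\ge v(r)=\sum_{j,k}|\Pi_{jk}|^2x_j(1-x_k)\ge\sum_k\Pi_{kk}^2x_k(1-x_k)\ge(1-r^2)\big(m(r)-m(r^2)\big)^2.$$
The last step is the Cauchy–Schwarz inequality. As $m(r^2)\sim m(r)/2$, the variance bounds follow.

Given $U$, the count is a sum of independent Bernoulli variables [HKPV, Theorem 4.5.3]. Its variance diverges, so it is asymptotically normal. ∎

## 6. The limit $L\to0$

In this section we prove Theorem 3. We write $\ell=\ell(r)$, so that $q=e^{-L\ell}$.

For a centred complex Gaussian $X$ of variance $v$ and fixed $\zeta_0$, we have $\frac d{dv}\mathbb E\log|\zeta_0+X|^2=v^{-1}e^{-|\zeta_0|^2/v}$. Take $v=(1-r^2)^{-L}-1$ and differentiate Jensen's formula. This gives
$$\mathbb E[n_L(r)\mid\zeta_0]=\frac{Lr^2}{1-r^2}\cdot\frac{e^{-q|\zeta_0|^2/(1-q)}}{1-q}.\tag{12}$$
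The first factor is $\mathbb E[n_L(r)]$.

### 6.1. Proof of Theorem 3(i)

The variable (12) has variance $\mathbb E[n_L(r)]^2/(e^{2L\ell}-1)$. After centring and normalising, it equals $\Phi_q(|\zeta_0|)$. It is an orthogonal projection of $n_L(r)$, so we need only show that the ratio of the two variances tends to $1$.

Put $y=\log|1-r^2e^{i\theta}|$ and $x=\ell+y\ge0$. Summing the variances of the Wiener chaos components in [BN, Section 3.1] gives
$$\frac{\operatorname{Var}n_L(r)}{\operatorname{Var}\mathbb E[n_L(r)\mid\zeta_0]}=\frac1{r^2}\int_{-\pi}^\pi(1-e^{-2x})\,\frac{e^{2L\ell}-1}{e^{2Lx}-1}\,\frac{d\theta}{2\pi}.$$
The logarithmic derivative of $e^{2Lx}-1$ is at most $2L+1/x$. The integrand therefore tends to $1$ for each $\theta\ne0$.

If $y\ge0$, the integrand is at most $1$. If $y<0$, it is at most
$$(1-e^{-2x})\frac\ell x\,e^{2L|y|}\le(1+2|y|)e^{2L|y|}.$$
Since $|y|\le\log(C/|\theta|)$, dominated convergence applies. ∎

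### 6.2. Proof of Theorem 3(ii)

Fix $\zeta_0\neq0$. By (12),
$$\mathbb E[n_L(r)\mid\zeta_0]=e^{(1-|\gamma|^2+o(1))\ell}.\tag{13}$$
This settles the case $|\gamma|>1$. Suppose that $|\gamma|<1$, and choose $\varepsilon>0$ with $|\gamma|^2+3\varepsilon<1$.

Replacing $\ell$ by $\ell-J$ multiplies (12) by $e^{-(1+|\gamma|^2)J}+o(1)$. It therefore suffices to fix $J$ and consider only the zeroes in the annulus $\mathcal A=\{\ell-J\le\ell(z)<\ell\}$. Let $Y$ be the counting measure of their arguments, divided by their expected number. We show that $Y\to\mathrm{GMC}^\gamma$ in probability. Constants may depend on $\gamma,\sigma,\varepsilon$ and $J$.

**Preliminaries.** The zeroes are the solutions of $u(z)=w$, where
$$w=-\frac{\zeta_0}{\sqrt L}=(\gamma+o(1))\ell,\qquad u(z)=\sum_{m\ge1}\alpha_m\zeta_mz^m,\qquad\alpha_m^2=\frac1m\prod_{j=1}^{m-1}\Big(1+\frac Lj\Big).$$
Let $u_k$ be the part of the series with $m\le e^k$, and put $\dot u(z)=(1-|z|^2)u'(z)$. We have $\mathbb E[u(z)\overline{u(z')}]=((1-z\bar z')^{-L}-1)/L$ and $L\ell^2=O(1)$. These give the following estimates for $z,z'\in\mathcal A$ and $k\le\ell$.

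- With $K_0=-\log(1-z\bar z')$, we have $\mathbb E[u(z)\overline{u(z')}]=K_0+O(L|K_0|^2)$. In particular $\operatorname{Var}u(z)=\ell+O(1)$.
- If $|z-z'|\lesssim e^{-k}$, then $\mathbb E[u_k(z)\overline{u(z')}]=k+O(1)$.
- We have $\operatorname{Var}\dot u(z)\to1$. The covariances of $\dot u(z)$ with $u(z')$ and $u_k(z')$ are $O(1)$.

**Step 1: separated points.** Let $z_1,z_2\in\mathcal A$ have arguments $\theta_1,\theta_2$ at least a fixed distance apart. The covariance of $u(z_1)$ and $u(z_2)$ is $-\log(1-e^{i(\theta_1-\theta_2)})+o(1)$. Inverting the covariance matrix, we find that their joint density at $(w,w)$, divided by the product of the marginal densities, is
$$|e^{i\theta_1}-e^{i\theta_2}|^{-2|\gamma|^2}+o(1).$$

Condition on $u(z_i)=w$ at one or both points. The variables $\dot u(z_i)$ at these points, together with any fixed finite set of the $\zeta_m$, are then asymptotically independent with variance $1$. Their means are $\gamma e^{-i\theta_i}+o(1)$ and $\gamma m^{-1/2}\sum_ie^{-im\theta_i}+o(1)$ respectively. All these estimates are uniform.

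The Cameron–Martin formula for the chaos (see [Be, S]) states that
$$\mathbb E\int\Psi(\theta,\zeta)\,\mathrm{GMC}^\gamma(d\theta)=\int\mathbb E\,\Psi\big(\theta,(\zeta_m+\gamma m^{-1/2}e^{-im\theta})_m\big)\frac{d\theta}{2\pi},$$
where $\zeta=(\zeta_m)_{m\ge1}$. Away from $\theta$, this shift multiplies $\mathrm{GMC}^\gamma(d\theta')$ by $|e^{i\theta}-e^{i\theta'}|^{-2|\gamma|^2}$. Comparing with the Kac–Rice formula, we obtain
$$\mathbb E\big[G\,Y^{\otimes n}(\varphi)\big]\to\mathbb E\big[G\,(\mathrm{GMC}^\gamma)^{\otimes n}(\varphi)\big],\qquad n=1,2.\tag{14}$$
Here $G$ is any bounded continuous function of finitely many $\zeta_m$. The function $\varphi$ is continuous, and it vanishes near the diagonal when $n=2$.

**Step 2: truncation.** Call a zero $a$ *$j$-good* if
$$\operatorname{Re}(\bar\gamma u_k(a))\le(|\gamma|^2+\varepsilon)k\quad\text{for all integers }j\le k\le\ell.$$
Let $Y_j$ be the part of $Y$ coming from $j$-good zeroes.

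Given $u(z)=w$, the variable $u_k(z)$ has mean $(\gamma+o(1))k+O(1)$ and variance at most $k+O(1)$. So the $k$-th inequality fails with probability $O(e^{-ck})$. By the Cauchy–Schwarz inequality, the same holds under the Palm measure, with a smaller $c$. Thus
$$\mathbb E[(Y-Y_j)(\mathbb T)]\lesssim e^{-cj}.\tag{15}$$
We claim that also
$$\limsup\mathbb E\big[Y_j^{\otimes2}\{|\theta-\theta'|\le e^{-j}\}\big]\lesssim e^{-cj}.\tag{16}$$

First take $z,z'\in\mathcal A$ at angular distance in $(e^{-k-1},e^{-k}]$, where $j\le k\le(1-\varepsilon)\ell$. The covariance matrix of $(u(z),u(z'))$ is
$$\begin{pmatrix}\ell&k\\k&\ell\end{pmatrix}+O(1),$$
and both its eigenvalues are comparable to $\ell$. Put $\kappa=\ell/(\ell+k)$. The joint density at $(w,w)$ is at most $C\exp(2\kappa k|w/\ell|^2)$ times the product of the marginal densities.

Given $u(z)=u(z')=w$, the variable $u_k(z)$ has mean $2\kappa kw/\ell+O(1)$ and variance $(2\kappa-1)k+O(1)$. Bound the indicator that $z$ is $j$-good by
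$$\exp\big(2(|\gamma|^2+\varepsilon)k-2\operatorname{Re}(\bar\gamma u_k(z))\big).$$
After the conditioning and this exponential tilt, $\dot u(z)$ and $\dot u(z')$ still have bounded means and variances. The intensity of good pairs, divided by $\rho_1(z)\rho_1(z')$, is therefore at most
$$C\exp\Big(k|\gamma|^2\big[2\kappa+2-4\kappa+(2\kappa-1)\big]+(2\varepsilon+o(1))k\Big)\lesssim e^{(|\gamma|^2+3\varepsilon)k}.$$
These pairs contribute $O\big(\sum_{k\ge j}e^{-(1-|\gamma|^2-3\varepsilon)k}\big)$ to (16).

It remains to treat pairs at angular distance at most $e^{-(1-\varepsilon)\ell}$, including the diagonal. Divide $\mathcal A$ into $\lceil e^\ell\rceil$ congruent sectors, and let $\mathcal N$ be the number of zeroes in one of them. The sector has bounded hyperbolic diameter. If $z_0$ is a point of it, Jensen's formula gives
$$\mathcal N\lesssim\log\max_\Delta|u-w|-\log|u(z_0)-w|,$$
where $\Delta$ is a hyperbolic disc of bounded radius about $z_0$. By subharmonicity $\mathbb E\max_\Delta|u|^2\lesssim\ell$, and $u(z_0)$ has bounded density. Hence $\mathbb E[\mathcal N^p]\le C_p\ell^p$ for every $p$.

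By (13), $\mathbb E[\mathcal N]=e^{-(|\gamma|^2+o(1))\ell}$. Hölder's inequality with large $p$ then gives $\mathbb E[\mathcal N^2]\le e^{-(|\gamma|^2+o(1))\ell}$. The expected number of remaining pairs is at most
$$Ce^{(1+\varepsilon)\ell}\,\mathbb E[\mathcal N^2]\le e^{(1-|\gamma|^2+\varepsilon+o(1))\ell}.$$
This is negligible compared with the square of (13), which proves (16).

**Step 3: conclusion.** By (14) and (16), each $Y_j(\mathbb T)$ is bounded in $L^2$. By (15), $Y(\mathbb T)$ is therefore uniformly integrable. Let $(\zeta,\mu)$ be a subsequential limit in law of $(\zeta,Y)$. By (15) and (16), $\mu$ has no atoms.

The case $n=1$ of (14) gives $\mathbb E[\mu\mid\zeta]=\mathrm{GMC}^\gamma$. The case $n=2$, with Fatou's lemma, gives
$$\mathbb E[\mu^{\otimes2}\mid\zeta]\le(\mathrm{GMC}^\gamma)^{\otimes2}$$
off the diagonal. Since $\mu$ has no atoms, this inequality holds everywhere. So $\operatorname{Var}[\mu(\varphi)\mid\zeta]=0$ for every continuous $\varphi\ge0$, that is, $\mu=\mathrm{GMC}^\gamma$. The limit is a function of $\zeta$, and the convergence therefore holds in probability. ∎

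## References

[A] L. D. Abreu, *Rigidity of the Peres–Virág class*, arXiv:2611.03118.

[Be] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).

[BL] M. Biskup and O. Louidor, *On intermediate level sets of two-dimensional discrete Gaussian free field*, Ann. Inst. Henri Poincaré Probab. Stat. 55 (2019).

[BN] J. Buckley and A. Nishry, *Gaussian complex zeroes are not always normal: limit theorems on the disc*, arXiv:2104.12598.

[Bu] A. I. Bufetov, *The conditional measures for the determinantal point process with the Bergman kernel*, arXiv:2112.15557.

[BQ] A. I. Bufetov and Y. Qiu, *Determinantal point processes associated with Hilbert spaces of holomorphic functions*, Comm. Math. Phys. 351 (2017).

[BQS] A. I. Bufetov, Y. Qiu and A. Shamov, *Kernels of conditional determinantal measures and the proof of the Lyons–Peres conjecture*, arXiv:1612.06751; J. Eur. Math. Soc. 23 (2021).

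[C] L. Carleson, *A representation formula for the Dirichlet integral*, Math. Z. 73 (1960).

[CN] R. Chhaibi and J. Najnudel, *On the circle, $GMC^\gamma=\varprojlim C\beta E_n$ for $\gamma=\sqrt{2/\beta}$, $(\gamma\le1)$*, arXiv:1904.00578.

[FGHZ] X. Fang, F. Guo, S. Hou and Q. Zhou, *Canonical analytic realizations of hyperbolic determinantal processes*, arXiv:2609.15506.

[GP] S. Ghosh and Y. Peres, *Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues*, Duke Math. J. 166 (2017).

[G] A. Goldman, *The Palm measure and the Voronoi tessellation for the Ginibre process*, Ann. Appl. Probab. 20 (2010).

[HS] H. Hedenmalm and S. Shimorin, *Gaussian analytic functions and operator symbols of Dirichlet type*, arXiv:1903.12223.

[HKPV] J. B. Hough, M. Krishnapur, Y. Peres and B. Virág, *Zeros of Gaussian analytic functions and determinantal point processes*, American Mathematical Society, 2009.

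[K] M. Krishnapur, *From random matrices to random analytic functions*, Ann. Probab. 37 (2009).

[Ly] R. Lyons, *Determinantal probability: basic properties and conjectures*, Proceedings of the ICM, Seoul, 2014.

[M] O. Macchi, *The coincidence approach to stochastic point processes*, Adv. in Appl. Probab. 7 (1975).

[PV] Y. Peres and B. Virág, *Zeros of the i.i.d. Gaussian power series: a conformally invariant determinantal process*, Acta Math. 194 (2005).

[R] G. Remy, *The Fyodorov–Bouchaud formula and Liouville conformal field theory*, Duke Math. J. 169 (2020).

[S] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).
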